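\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sn}{\mathcal{S}_n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\des}{\operatorname{des}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Riffle shuffles from an arbitrary order]{Riffle shuffles of a deck with repeated cards\\ from an arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A deck of $n$ cards of $m$ types is riffle shuffled. Does its total variation distance to uniformity fall abruptly, however the cards were arranged at the start? We show that the answer is yes exactly when $m=n^{1-o(1)}$, and in that case we give a formula for the cutoff time of each arrangement. Two results lie behind this. Beyond $\log_2 n$ shuffles, every deck has an asymptotically log-normal likelihood ratio, so the error function found by Bayer and Diaconis for distinct cards is universal. Shortly before $\log_2 n$ shuffles, every nonincreasing curve is the limiting distance of some sequence of decks, and two colors suffice.
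\end{abstract}

\maketitle

\section{Introduction}

The number of shuffles needed to mix a deck is usually quoted without saying how the deck was arranged beforehand. For distinct cards nothing is lost, since any two arrangements differ by a relabelling. Once cards repeat, each arrangement poses its own problem. In this paper we treat these problems together, and ask which features of the starting order decide when and how the deck becomes random.

A \emph{deck} is a word $w=w_1\cdots w_n$ in $m$ types, with $D_u\ge1$ cards of type $u$. In an \emph{$a$-shuffle}, the positions of the new deck get independent uniform labels from $\{0,\dots,a-1\}$. The old deck is cut into piles whose sizes are the label counts, and pile $k$ fills the positions labelled $k$, keeping its order. The case $a=2$ is the Gilbert--Shannon--Reeds model. Let $\sigma(i)$ be the new position of card $i$, and let $\des\sigma$ count the $i$ with $\sigma(i)>\sigma(i+1)$. Bayer and Diaconis \cite{BD} show that $t$ ordinary shuffles amount to one $2^t$-shuffle, and that $\sigma$ has probability
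\begin{equation}\label{eq:BD}
Q_a(\sigma)=\frac1{a^n}\binom{a+n-1-\des\sigma}{n}.
\end{equation}
We also use their geometric description. Take uniform order statistics $X_1<\dots<X_n$ in $[0,1]$, give card $i$ the \emph{location} $Y_i=aX_i \bmod 1$, and sort by location. The unordered set of locations is a uniform sample independent of $\sigma$. A test of the shuffled deck may therefore use locations as well as types.

Let $P_a^w$ be the law of the shuffled deck and $U$ the uniform law on the rearrangements of $w$. We study the nonincreasing function
\[
d_w(t)=\|P^w_{2^t}-U\|_{TV}.
\]
A sequence of decks has \emph{cutoff} at $t_n$ if, for each $\varepsilon>0$, the distance tends to $1$ for $t\le(1-\varepsilon)t_n$ and to $0$ for $t\ge(1+\varepsilon)t_n$.

For distinct cards, cutoff occurs at $\frac32\log_2n$ and its shape is an error function \cite{BD}. Sellke \cite{Se} and Sellke, Shi and Wang \cite{SSW} prove cutoff for distinct cards under much more general cuts. Repeated cards were taken up by Conger and Viswanath \cite{CV1,CV2}. They express $P^w_a(w')$ through the descents of the permutations carrying $w$ to $w'$, show that computing it is $\#P$-complete, and estimate distances by Monte Carlo. Assaf, Diaconis and Soundararajan \cite{ADS1,ADS2} find the separation distance for a sorted deck and the total variation distance for a single card. These papers all observe that the starting order matters. The closest result to ours is due to Conger and Howald \cite{CH}, who fix an arbitrary deck and compute the term of order $1/a$ in $P^w_a$ as $a\to\infty$. That term can vanish, and their expansion is not uniform in the deck, so it does not locate the mixing time. Shen \cite{Sh} obtains cutoff profiles for random transpositions with repeated cards, where symmetry makes the starting order irrelevant.

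Our main result, Corollary \ref{cor:main}, is that
\begin{center}
\emph{all decks with $n$ cards of $m\ge2$ types have cutoff if and only if $m=n^{1-o(1)}$.}
\end{center}
The cutoff time depends on the arrangement as follows. Let $\kappa_r(w,w')$ be the $r$th cumulant of $\des\sigma$, where $\sigma$ is uniform among the permutations carrying $w$ to $w'$. Let $V_r(w)$ be the variance of $\kappa_r(w,w')/r!$ when $w'$ has law $U$. Then cutoff occurs at
\begin{equation}\label{eq:tstar}
t_*(w)=\log_2n+\sup_{r\ge1}\frac1{2r}\log_2\max\bigl(1,V_r(w)\bigr).
\end{equation}
If the average multiplicity $n/m$ is bounded, as in a shoe made of several packs, then every arrangement has a bounded cutoff window, and we find its profile. For instance, two packs in the same order need $\frac32\log_2n$ shuffles, but only $\frac54\log_2n$ if the second pack is reversed.

In Section \ref{sec:young}, we expand the logarithm of the transition probability in a series that converges uniformly over all decks. Section \ref{sec:shape} deduces the universal shape of the distance beyond $\log_2n$ shuffles, and Section \ref{sec:rule} derives \eqref{eq:tstar}. Section \ref{sec:many} applies this to decks with many types. Section \ref{sec:res} constructs decks with any prescribed distance profile on an interval below $\log_2n$, which gives the converse. One case remains open: if there are few types and $t_*=(1+o(1))\log_2n$, we show only that $t_*$ is an upper bound for the mixing time.

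Throughout, $N=n/a$ is the mean pile size, $e(x)=e^{2\pi\ii x}$, and $\Phi$ is the standard normal distribution function. Constants $C$ are absolute unless we say otherwise.

\section{Descents on a Young subgroup}\label{sec:young}

In this section, we write the chance of an arrangement as an average over a Young subgroup and expand its logarithm.

Fix $w$, and let $G$ be the group of $\pi\in\Sn$ with $w_{\pi(j)}=w_j$ for all $j$. Let $x_1,\dots,x_n$ be independent and uniform on $[0,1]$, and give $x_j$ the type $w_j$. Reading the types from left to right produces a word $w'$ with law $U$. For $\pi\in G$, sending card $i$ to the rank of $x_{\pi(i)}$ carries $w$ to $w'$, and each such permutation arises once. Hence, for small $\lambda$,
\begin{equation}\label{eq:F}
F_\lambda:=\log\avg_{\pi\in G}\exp\bigl(-\lambda\,\#\{i:x_{\pi(i)}>x_{\pi(i+1)}\}\bigr)
=\sum_{r\ge1}\frac{(-\lambda)^r}{r!}\kappa_r(w,w').
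\end{equation}
Let $R_\lambda$ be the probability on $\Sn$ proportional to $e^{-\lambda\des\sigma}$. If $w$ is permuted according to $R_\lambda$, the result has density
\[
L_\lambda=e^{F_\lambda}/\E e^{F_\lambda}
\]
with respect to $U$.

Now introduce commuting variables $b_{jj'}$ for $j\ne j'$, and set
\[
W(\pi)=\prod_{i=1}^{n-1}\bigl(1+b_{\pi(i)\pi(i+1)}\bigr),\qquad Z=\avg_{\pi\in G}W(\pi).
\]
Expand $\log Z=\sum_\gamma\varphi_\gamma b^\gamma$ as a formal power series. We write $|\gamma|$ for the degree of a monomial, and $j\in\gamma$ if one of its variables has $j$ as an index.

\begin{proposition}\label{prop:expand}
Let $\theta=10^{-3}$. For every deck and every $j$,
\[
\sum_{\gamma\ni j}|\varphi_\gamma|\,\theta^{|\gamma|}\le1 .
\]
\end{proposition}

The induction below is modelled on the proofs by Barvinok \cite{Ba} and Barvinok and Sober\'on \cite{BS} that certain partition functions have no zeros. We run it in a Banach algebra in order to control coefficients. Related cumulant bounds for uniform permutations appear in F\'eray \cite{Fe}.

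\begin{proof}
Work in the algebra of power series with finite norm $\|\sum c_\gamma b^\gamma\|=\sum|c_\gamma|\theta^{|\gamma|}$. An \emph{assignment} $\alpha$ is the restriction of an element of $G$ to a set of cards. Let $Z_\alpha$ be the average of $W(\pi)$ over the $\pi\in G$ that extend $\alpha$. We claim that $Z_\alpha$ is invertible and that
\begin{equation}\label{eq:ind}
\|Z_{\alpha'}/Z_\alpha-1\|\le12\theta
\end{equation}
whenever $\alpha'$ extends $\alpha$ by one card. A complete assignment has no extensions, and its $Z_\alpha$ is a product of invertible factors. Fix $\alpha$ and assume the claim for all larger assignments.

Let $\beta$ be a larger assignment, and obtain $\tilde\beta$ by exchanging the images of two assigned cards of the same type. The exchange multiplies $W(\pi)$ by an element $S$ that involves at most four new factors and the inverses of at most four old ones. Thus
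\[
\|S-1\|\le\Bigl(\frac{1+\theta}{1-\theta}\Bigr)^4-1\le9\theta .
\]
Moreover $S$ is determined by the extension $\beta^+$ of $\beta$ to the neighbors of the two cards, of which there are at most four. So $Z_{\tilde\beta}-Z_\beta=\avg_{\beta^+}Z_{\beta^+}(S-1)$, and the induction hypothesis gives
\begin{equation}\label{eq:swap}
\|Z_{\tilde\beta}/Z_\beta-1\|\le9\theta(1+12\theta)^4\le10\theta .
\end{equation}

Now let $\alpha'$ and $\alpha''$ extend $\alpha$ by $i\mapsto j$ and $i\mapsto j'$ respectively, with $j\neq j'$. Then $Z_{\alpha'}$ is the average of $Z_\beta$, where $\beta$ extends $\alpha'$ by $i'\mapsto j'$ and $i'$ runs over the unassigned cards of that type. Exchanging the images of $i$ and $i'$ gives the corresponding formula for $Z_{\alpha''}$. By \eqref{eq:swap}, and \eqref{eq:ind} applied to $\alpha'$,
\[
\|Z_{\alpha''}/Z_{\alpha'}-1\|\le10\theta(1+12\theta)\le11\theta .
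\]
Averaging over all available $j'$, including $j$, yields $\|Z_\alpha/Z_{\alpha'}-1\|\le11\theta$. The claim for $\alpha$ follows.

Finally, let $Z^{(j)}$ be $Z$ with all variables having index $j$ set to zero. This removes at most two factors from $W(\pi)$. They are determined by the card sent to $j$ and the images of its two neighbors. Conditioning on these three values and using \eqref{eq:ind},
\[
\|Z^{(j)}/Z-1\|\le(1+12\theta)^3\bigl((1-\theta)^{-2}-1\bigr)\le3\theta .
\]
The sum in the proposition equals $\|\log Z-\log Z^{(j)}\|$, which is at most $4\theta$.
\end{proof}

Say that a function $F(x_1,\dots,x_n)$ is \emph{$\eta$-regular} if it has the following two properties. First, changing one variable changes $F$ by at most $\eta$. Second, there is a symmetric nonnegative matrix $M$ with row sums at most $\eta$ such that every mixed second difference of $F$ in $x_j$ and $x_{j'}$, $j\ne j'$, is at most $M_{jj'}$ in absolute value.

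\begin{corollary}\label{cor:reg}
For every deck, $F_\lambda$ is analytic with $|F_\lambda|\le n$ for complex $|\lambda|\le\theta/2$, and
\begin{equation}\label{eq:Vr}
V_r\le n\,(2/\theta)^{2r}.
\end{equation}
For $0<\lambda\le\theta/4$, the function $F_\lambda$ is $(8\lambda/\theta)$-regular.
\end{corollary}

\begin{proof}
We get $F_\lambda$ from $\log Z$ by putting $b_{jj'}=(e^{-\lambda}-1)\mathbf 1\{x_j>x_{j'}\}$, which has modulus at most $2|\lambda|$. Proposition \ref{prop:expand} shows that $|F_\lambda|\le n$, and that changing $x_j$ changes $F_\lambda$ by at most $2|\lambda|/\theta$. By Cauchy's estimate, it changes $\kappa_r/r!$ by at most $(2/\theta)^r$. The Efron--Stein inequality now gives \eqref{eq:Vr}.

For the mixed differences take $M_{jj'}=2\sum_{\gamma\ni j,j'}|\varphi_\gamma|(2\lambda)^{|\gamma|}$. A monomial involves at most $2|\gamma|$ indices, and $k y^k\le y$ for $k\ge1$ and $0\le y\le1/2$. So the row sums are at most $8\lambda/\theta$.
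\end{proof}

It remains to compare $R_\lambda$ with a true shuffle.

\begin{proposition}\label{prop:compare}
If $N\le\theta/8$, there is $\lambda=\lambda(n,a)$ with $|\lambda/N-1|\le2N$ such that $Q_a\le(1+CN^2)R_\lambda$. Consequently the density $L^a=P^w_a/U$ satisfies
\[
L^a\le(1+CN^2)L_\lambda,\qquad \E|L^a-L_\lambda|\le CN^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:BD}, $Q_a$ is proportional to $e^{\psi(\des\sigma)}$, where $\psi(d)=\sum_{k=0}^{n-1}\log(a-d+k)$. On $[0,n-1]$ we have
\[
\frac n{a+n}\le-\psi'\le\frac n{a-n},\qquad -\frac{4n}{a^2}\le\psi''\le0 .
\]
Let $d(\lambda)$ be the mean number of descents under $R_\lambda$. By continuity, some $\lambda$ between $n/(a+n)$ and $n/(a-n)$ satisfies $\lambda=-\psi'(d(\lambda))$. For this $\lambda$, the measure $Q_a$ is proportional to $hR_\lambda$ for a function $h$ with
\[
\exp\bigl(-2n(\des\sigma-d(\lambda))^2/a^2\bigr)\le h\le1 .
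\]
The variance of $\des\sigma$ under $R_\lambda$ is the second derivative of $F_\lambda$ for a deck with only one type. By Corollary \ref{cor:reg} and Cauchy's estimate, it is at most $Cn$. Jensen's inequality shows that the $R_\lambda$-mean of $h$ is at least $e^{-CN^2}$, which proves the pointwise bounds. The last assertion follows because both densities have mean $1$.
\end{proof}

\section{A universal shape}\label{sec:shape}

The variance of $F_\lambda$ may be far smaller than the bounds of the last section suggest, because different parts of the deck can cancel. We therefore need a limit theorem whose errors are measured against the true variance. The next proposition is in the spirit of Chatterjee's second order Poincar\'e inequalities \cite{Ch}.

We use the following fact. Let $T\ge0$ be a function of independent variables, and let $T^{(j)}$ be its value after the $j$th variable is resampled. Suppose that $\sum_j(T-T^{(j)})_+^2\le\alpha T$ always. Then
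\begin{equation}\label{eq:BLM}
\Var T\le\alpha\,\E T,\qquad
\log\E e^{y(T-\E T)}\le\frac{y^2\alpha\,\E T}{1-\alpha y}\quad(0<y<1/\alpha).
\end{equation}
The first bound is the Efron--Stein inequality, and the second is Theorem 5 of Boucheron, Lugosi and Massart \cite{BLM}.

\begin{proposition}\label{prop:lognormal}
Let $F$ be an $\eta$-regular function of independent variables, with variance $s^2$, and put $L=e^F/\E e^F$. Then
\begin{equation}\label{eq:mgf}
\E e^{y(F-\E F)}\le e^{4y^2s^2}\qquad\text{for }|y|\le1/(6\eta).
\end{equation}
Consider a sequence of such functions with $\eta\to0$. If $s\to s_0<\infty$, then $L$ converges in law, with all positive moments, to $\exp(s_0\xi-s_0^2/2)$, where $\xi$ is standard normal. If $s\to\infty$, then $L\to0$ in probability.
\end{proposition}

\begin{proof}
Reveal the variables in order, and let $\Delta_j$ be the martingale differences of $F$, so that $|\Delta_j|\le\eta$. Put
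\[
v_j^2=\E[\Delta_j^2\mid x_1,\dots,x_{j-1}],\qquad T=\sum_jv_j^2 ,
\]
and note that $\E T=s^2$. Changing $x_{j'}$ leaves $v_j$ fixed for $j\le j'$. For $j>j'$ it changes $\Delta_j$ by an average of mixed differences, so it changes $v_j$ by at most $M_{jj'}$. By convexity of the square, $T-T^{(j')}\le2(Mv)_{j'}$. The operator norm of $M$ is at most $\eta$, so \eqref{eq:BLM} holds with $\alpha=4\eta^2$.

Since $e^z\le1+z+z^2$ for $|z|\le1$, we have $\E e^{2y(F-\E F)-4y^2T}\le1$. By Cauchy--Schwarz, the left side of \eqref{eq:mgf} is at most $(\E e^{4y^2T})^{1/2}$. By \eqref{eq:BLM}, this is at most $e^{4y^2s^2}$.

Suppose $\eta\to0$ and $s$ is bounded away from $0$. Then $\max_j|\Delta_j|/s\to0$ and $\Var(T/s^2)\le4\eta^2/s^2\to0$. These are sufficient conditions for the martingale central limit theorem \cite[Section 3.2]{HH}, so $(F-\E F)/s$ converges in law to $\xi$. Together with \eqref{eq:mgf}, this settles the case $0<s_0<\infty$. If $s_0=0$, then \eqref{eq:mgf} and Chebyshev's inequality suffice.

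If $s\to\infty$, then for each fixed $A$ the event $F-\E F>As$ has probability bounded away from $0$. Hence $s^{-1}\log\E e^{F-\E F}\to\infty$. Since $(F-\E F)/s$ is tight, $\log L\to-\infty$ in probability.
\end{proof}

Write $\chi^2=\E(L^a-1)^2$ for the chi-square distance between $P^w_a$ and $U$.

\begin{theorem}\label{thm:shape}
As $a/n\to\infty$, uniformly over all decks, whatever their composition and order,
\[
\|P_a^w-U\|_{TV}=2\Phi\Bigl(\tfrac12\sqrt{\log(1+\chi^2)}\Bigr)-1+o(1).
\]
We also have $\|P_a^w-U\|_{TV}=2\Phi(s/2)-1+o(1)$, where $s^2=\Var F_{\lambda(n,a)}$.
\end{theorem}

\begin{proof}
It is enough to consider sequences along which $s\to s_0\in[0,\infty]$. Corollary \ref{cor:reg} lets us apply Proposition \ref{prop:lognormal} to $F_\lambda$, and Proposition \ref{prop:compare} transfers the conclusions from $L_\lambda$ to $L^a$. If $s_0<\infty$, then
\[
\tfrac12\E|L^a-1|\to2\Phi(s_0/2)-1,\qquad \E(L^a)^2\to e^{s_0^2}.
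\]
If $s_0=\infty$, then $L^a$ has mean $1$ and tends to $0$ in probability. So the total variation distance tends to $1$ and $\chi^2\to\infty$.
\end{proof}

\section{A rule of thumb for every order}\label{sec:rule}

We now locate the time at which $s$ passes from large to small. Note that \eqref{eq:Vr} gives $\log_2n\le t_*\le\frac32\log_2n+C$ for every deck.

\begin{theorem}\label{thm:rule}
For every deck and every $t$,
\[
d_w(t)\le C\,2^{t_*-t}.
\]
Fix $\delta>0$, put $R=\lceil2/\delta\rceil$, and consider decks with $n\to\infty$ and $t_*\ge(1+\delta)\log_2n$.
\begin{enumerate}
\item For large $n$, the supremum in \eqref{eq:tstar} is attained at some $r\le R$.
\item If $t_*-t\to\infty$, then $d_w(t)\to1$.
\item If $t-t_*$ is bounded, then $d_w(t)=2\Phi(s/2)-1+o(1)$, where
\[
s^2=\Var_{w'}\Bigl(\sum_{r=1}^R\frac{(-n/2^t)^r}{r!}\,\kappa_r(w,w')\Bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
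Let $A=2^{t_*}/n\ge1$, so that $V_r^{1/2}\le A^r$ for all $r$. If $\lambda A$ is less than a small absolute constant, then \eqref{eq:F} and \eqref{eq:mgf} give
\begin{equation}\label{eq:upper}
(\Var F_\lambda)^{1/2}\le\sum_{r\ge1}(\lambda A)^r\le2\lambda A,\qquad \E L_\lambda^2\le e^{64(\lambda A)^2}.
\end{equation}
With Proposition \ref{prop:compare} and Cauchy--Schwarz, we get $d_w(t)\le CNA=C2^{t_*-t}$ when $NA$ is small. Otherwise this bound is trivial.

Now assume $A\ge n^\delta$. For $r>R$, \eqref{eq:Vr} gives $V_r^{1/2r}\le Cn^{\delta/4}$, which proves (1). Let
\[
p(\lambda)=\sum_{r=1}^R\frac{(-\lambda)^r}{r!}(\kappa_r-\E\kappa_r),
\]
a polynomial with values in $L^2(U)$. By \eqref{eq:Vr} again,
\begin{equation}\label{eq:trunc}
(\Var F_\lambda)^{1/2}=\|p(\lambda)\|_2+o(1)\qquad\text{uniformly for }0<\lambda\le n^{-\delta/2}.
\end{equation}
If $t-t_*$ is bounded, each term of $p(N)$ is bounded in $L^2$, and $\lambda/N\to1$. So (3) follows from \eqref{eq:trunc} and Theorem \ref{thm:shape}.

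For (2), the terms of $p$ might cancel at time $t$, so we look at $R$ consecutive times. Since $d_w$ is nonincreasing, we may assume $t_*-t\le\frac\delta4\log_2n$. Put $\lambda_j=\lambda(n,2^{t+j})$ for $0\le j<R$. The matrix with entries $(\lambda_j/\lambda_0)^r$ converges to the invertible Vandermonde matrix $(2^{-jr})$. Hence, for some $c_R>0$ and all large $n$,
\[
\max_j\|p(\lambda_j)\|_2\ge c_R\max_{r\le R}\lambda_0^rV_r^{1/2}\ge c_R\,\lambda_0A\to\infty .
\]
The second inequality uses (1) and $\lambda_0A\ge1$. By \eqref{eq:trunc} and Theorem \ref{thm:shape}, $\max_jd_w(t+j)\to1$. Therefore $d_w(t)\to1$.
\end{proof}

\begin{remark}
For fixed $r$, the cumulant $\kappa_r$ is a polynomial of degree at most $r$ in the indicators $\mathbf 1\{x_j>x_{j'}\}$. Its coefficients depend on probabilities of assignments of at most $2r$ cards. So for fixed $\delta$, the quantities $t_*$ and $s$ in Theorem \ref{thm:rule} can be computed in polynomial time, although exact transition probabilities are $\#P$-hard \cite{CV2}.
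\end{remark}

The first variance has a closed form. As in \cite{CH}, let $W_{uv}$ be the number of occurrences of $uv$ at adjacent places of $w$, minus the number of occurrences of $vu$.

\begin{proposition}\label{prop:V1}
For every deck,
\[
V_1=\frac1{12}\sum_{u<v}\frac{W_{uv}^2}{D_uD_v}+\frac{\mathbf 1\{w_1\ne w_n\}}{12}\Bigl(\frac1{D_{w_1}}+\frac1{D_{w_n}}\Bigr).
\]
\end{proposition}

\begin{proof}
Averaging each descent separately, as Conger and Howald do, gives
\[
\kappa_1=\frac{n-1}2-\frac12\sum_{u<v}W_{uv}\avg_{w_j=u,\ w_{j'}=v}\operatorname{sgn}(x_{j'}-x_j).
\]
Write $\operatorname{sgn}(y-x)=2(y-x)+g(x,y)$. Then $g$ has mean zero in each variable separately, and $\E g^2=1/3$. The terms in $g$ are orthogonal and give the first sum. The linear terms telescope along the deck to $\bar x_{w_1}-\bar x_{w_n}$, where $\bar x_u$ is the mean of the $x_j$ of type $u$. This gives the second term.
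\end{proof}

\begin{table}[ht]
\caption{\label{tab:52}Total variation distance after $t$ shuffles of $52$ cards.}
\begin{tabular}{l|ccccccc}
\hline
$t$&4&5&6&7&8&9&10\\ \hline
distinct cards, exact \cite{BD}&1.00&.924&.614&.334&.167&.085&.043\\
first term&.999&.912&.607&.331&.169&.085&.043\\ \hline
sorted ranks, Monte Carlo \cite{CV2}&.481&.215&.105&.052&.026&.013&.007\\
first term&.400&.207&.104&.052&.026&.013&.007\\ \hline
\end{tabular}
\end{table}

\noindent\textit{Remarks on Table \ref{tab:52}.} The rows marked `first term' give $2\Phi(s/2)-1$ with $s=n2^{-t}\sqrt{V_1}$. For distinct cards $V_1=(n+1)/12$, and we recover the asymptotic formula of \cite{BD}. The lower rows concern four aces above four twos, and so on, for which $V_1=5/48$. The table is only an illustration, since our error terms are not numerically effective at this size.

\section{Decks with many types}\label{sec:many}

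Theorem \ref{thm:rule} leaves open the possibility that a deck mixes well before $\log_2n$ shuffles. When there are many types, no arrangement can do so.

\begin{theorem}\label{thm:many}
If $m=n^{1-o(1)}$, then every sequence of decks has cutoff at $t_*(w)$.

Moreover, for each $k$ there is $\delta>0$ such that, for large $n$, every deck with $m\ge n/k$ has $t_*\ge(1+\delta)\log_2n$. Such decks therefore have a bounded window, with the profile given in Theorem \ref{thm:rule}.
\end{theorem}

\begin{proof}
Call a type \emph{rare} if it has at most $2n/m$ cards. At least $m/2$ types are rare. Choose one card of each rare type.

Suppose $m=n^{1-o(1)}$, and fix $\varepsilon>0$. Theorem \ref{thm:rule} gives the upper bound. It also gives the lower bound when $t_*\ge(1+\varepsilon/2)\log_2n$. It remains to show that the distance tends to $1$ when $a\le n^{1-\varepsilon/2}$.

Two of the chosen cards, of types $u$ and $v$, start at distance $d=n^{o(1)}$. Since $a(X_{i+d}-X_i)$ has mean $ad/(n+1)$, their locations are within $n^{-\varepsilon/4}$ on the circle with probability tending to $1$. Under $U$, the chance that some card of type $u$ is this close to some card of type $v$ is at most $2D_uD_vn^{-\varepsilon/4}\to0$. This proves the first assertion.

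Now suppose $m\ge n/k$. In the rest of the proof, constants may depend on $k$. Consider a random walk $x_1,\dots,x_n$ on the circle with uniform start and exponential steps of rate $\lambda$. Its density is proportional to
\[
\exp\bigl(-\lambda(\#\{i:x_i>x_{i+1}\}+x_n-x_1)\bigr),
\]
so the average of this density over $G$ is at most $e^{2\lambda}L_\lambda$. For $u<v$, the $G$-invariant functions
\[
(D_uD_v)^{-1/2}\sum_{w_j=u,\ w_{j'}=v}e(x_{j'}-x_j)
\]
are orthonormal under the uniform measure. Under the walk, $e(x_{j+d}-x_j)$ has mean $z^d$, where $z=\lambda/(\lambda-2\pi\ii)$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{u<v}\frac{|f_{uv}(z)+f_{vu}(\bar z)|^2}{D_uD_v}\le e^{4\lambda}\,\E L_\lambda^2,
\qquad f_{uv}(z)=\sum_{\substack{j<j'\\ w_j=u,\ w_{j'}=v}}z^{j'-j}.
\end{equation}

For large $n$, at least $n/4k$ of the gaps between successive chosen cards have length at most $8k$. Each gives a different pair of rare types. For such a pair, $f_{uv}$ and $f_{vu}$ have no constant term, their coefficients are nonnegative integers with total at most $4k^2$, and one of them has a term of degree at most $8k$.

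Note that $\bar z=z/(2z-1)$. We claim that the power series
\[
f_{uv}(z)+f_{vu}\bigl(z/(2z-1)\bigr)
\]
vanishes at $0$ to order at most some $r=r(k)$. Otherwise, a coefficientwise limit would give polynomials $f$ and $g$ without constant term, not both zero, such that $f(z)+g(z/(2z-1))=0$ identically. The pole at $z=1/2$ forces $g=0$, and then $f=0$, a contradiction.

The series has integer coefficients and is bounded by $4k^2$ on $|z|\le1/4$. Its modulus is therefore at least $|z|^r/2$ for all small $|z|$. Take $\lambda=c\,n2^{-t_*}$ with $c>0$ a sufficiently small constant. By \eqref{eq:upper}, the right side of \eqref{eq:bessel} is bounded. Hence $n\lambda^{2r}\le C$, which says that $t_*\ge(1+\frac1{2r})\log_2n-C$.
\end{proof}

\begin{table}[ht]
\caption{\label{tab:two}Cutoff times, up to $O(1)$, for two packs with $n=2m$.}
\begin{tabular}{l|l}
\hline
starting order&cutoff time\\ \hline
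$1\,2\cdots m\ \ 1\,2\cdots m$&$\frac32\log_2n$\\[2pt]
$1\,2\cdots m\ \ m\cdots2\,1$&$\frac54\log_2n$\\[2pt]
the same, with $j\ge\sqrt n$ disjoint adjacent swaps in one pack&$\log_2n+\frac12\log_2j$\\ \hline
\end{tabular}
\end{table}

\noindent\textit{Remarks on Table \ref{tab:two}.} By \eqref{eq:Vr}, the terms with $r\ge2$ contribute at most $\frac14\log_2n+C$ to \eqref{eq:tstar}. Proposition \ref{prop:V1} shows that $V_1$ has order $n$ in the first row and order $j$ in the third, which settles those rows. In the second row $V_1=0$. There the types $u$ and $u+1$ contribute $2\operatorname{Re}z+O(\lambda^4)$ to the numerator in \eqref{eq:bessel} for each $u\le m-2$. Since $\operatorname{Re}z$ has order $\lambda^2$, the argument above applies with $r=2$. Thus two packs already realize every cutoff constant between $\frac54$ and $\frac32$.

\section{Resonance at work}\label{sec:res}

Consider two red cards whose distance is a multiple of $q=n/2^{t_0}$. If they are not too far apart, they tend to land close together after $t_0$ shuffles. With $i$ fewer shuffles, their displacement on the circle tends to be near a multiple of $2^{-i}$. This pattern is finer, but for many values of $i$ it is just as easy to detect. So a population of such pairs creates a plateau in the distance, and by superposing plateaus we can draw any curve.

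\begin{theorem}\label{thm:any}
Let $0<\beta<1$, and put $\alpha=\beta/20$ and $J=(1-\frac32\alpha,\,1-\alpha)$. Let $f:J\to[0,1]$ be nonincreasing, and suppose $2\le m_n\le n^{1-\beta}$. Then there are decks $w$ with $n$ cards and exactly $m_n$ types such that
\[
d_w(\lfloor x\log_2n\rfloor)\to f(x)
\]
at every continuity point $x$ of $f$.
\end{theorem}

We have not tried to make $J$ large. Taking $f=1/2$ along a subsequence on which $m_n\le n^{1-\beta}$, and recalling Theorem \ref{thm:many}, we obtain the main result.

\begin{corollary}\label{cor:main}
Let $2\le m_n\le n$. Every sequence of decks with $n$ cards and $m_n$ types has cutoff if and only if $\log m_n/\log n\to1$.
\end{corollary}

The proof of Theorem \ref{thm:any} needs two preliminary results. The first concerns the matrix $P_a(i,j)$ studied in \cite{ADS1}, which gives the chance that the card at position $i$ moves to position $j$.

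\begin{proposition}\label{prop:one}
Fix $r\ge1$. If $n$ is large, $a\ge3$ and $n/4\le i\le3n/4$, then for all $j$,
\[
|P_a(i,j)-1/n|\le C_r\,(n/a^2)^{r/2}.
\]
\end{proposition}

\begin{proof}
Conditioning on the label of position $j$ gives
\[
G_{n,j}(y):=\sum_iP_a(i,j)y^{i-1}=\frac1a\sum_{k=0}^{a-1}p_{k+1}^{\,j-1}\,p_k^{\,n-j},\qquad p_k=1+(y-1)\frac ka .
\]
Hence $G_{n,j+1}-G_{n,j}=(y-1)G_{n-1,j}/a$. Also $\sum_jG_{n,j}=1+y+\dots+y^{n-1}$.

For $1\le l\le r$, consider the coefficient of $y^{i-1}$ in $(y-1)^lG_{n-l,j}$, and let $E_l$ be its largest absolute value over $j$. These coefficients sum to zero over $j$, because $(y-1)^{l-1}(y^{n-l}-1)$ has no term of degree $i-1$. So the recursion gives $E_l\le(n/a)E_{l+1}$ for $l<r$. In the same way $|P_a(i,j)-1/n|\le(n/a)E_1$. It remains to show that $E_r\le C_rn^{-r/2}$.

Each summand of $G_{n-r,j}$ is the generating function of a sum of independent Bernoulli variables. Their parameters are all at most $2/3$ or all at least $1/3$. If the mean is within $n/8$ of $i$, the variance is therefore at least a constant times $n$. Fourier inversion then bounds the $r$th differences of the point probabilities by $\int|\vartheta|^re^{-n\vartheta^2/C}d\vartheta\le C_rn^{-r/2}$. If the mean is farther from $i$, Hoeffding's inequality makes the relevant probabilities exponentially small.
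\end{proof}

The second result concerns $K$ random points on the circle. Suppose that $2k$ of them form $k\le K/32$ independent pairs, and that the rest are independent and uniform. In pair $p$, the first point is uniform and the second differs from it by an independent displacement $\Delta_p$. Put
\[
b_p(\ell)=\E\, e(\ell\Delta_p),\qquad
\rho_\ell=\frac2K\sum_p\operatorname{Re}b_p(\ell),\qquad
\omega_\ell=\max_p|b_p(\ell)| .
\]
For a square summable sequence $\gamma$ with $|\gamma_\nu|<1$, let $\tau(\gamma)$ be the total variation distance between two sequences of independent exponential variables, one with means $1+\gamma_\nu$ and the other with means $1$.

\begin{proposition}\label{prop:pairs}
Let $K\to\infty$. Suppose that $\sum_{\ell\ge1}\omega_\ell=o(\sqrt K)$, and that $(\rho_\ell)_{\ell\ge1}$ converges in $\ell^2$ to $\gamma$ after a relabelling that may depend on $K$. Let $L$ be the density of the unordered configuration with respect to $K$ independent uniform points. Then $\E L^2$ is bounded and $\frac12\E|L-1|\to\tau(\gamma)$.
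\end{proposition}

\begin{proof}
We show that a few statistics account for the whole second moment, an idea familiar from small subgraph conditioning \cite{Ja}.

Let $Z_\ell$, $\ell\ne0$, be independent standard complex Gaussians. Put
\[
y_p=\frac1K\sum_{\ell\neq0}b_p(\ell)Z_\ell Z_{-\ell},\qquad\text{so that}\qquad\sum_py_p=\sum_{\ell\ge1}\rho_\ell Z_\ell Z_{-\ell}.
\]
The density of pair $p$ is $1$ plus a kernel with mean zero in each variable. Expand the product of these densities and symmetrize. Terms that use different numbers $q$ of pairs are orthogonal. For a kernel $\phi$ in $2q$ variables with mean zero in each, the symmetrization over $K$ variables has squared norm $(2q)!\|\phi_{\rm sym}\|^2/(K)_{2q}$, where $(K)_{2q}$ is a falling factorial. By Wick's formula, $(2q)!\|\phi_{\rm sym}\|^2$ is the second moment of the polynomial obtained by replacing each $e(\ell x)$ in $\phi$ by $Z_\ell$. Therefore
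\begin{equation}\label{eq:second}
\E L^2=\sum_{q=0}^k\frac{K^{2q}}{(K)_{2q}}\,\E|\mathrm e_q(y_1,\dots,y_k)|^2,
\end{equation}
where $\mathrm e_q$ is the elementary symmetric polynomial.

Since $(K)_{2q}\ge(K/2)^{2q}$, the $q$th term is at most $4^{-q}\,\E\prod_p|1+4y_p|^2$. To bound this expectation, let $B=\sum_{\ell\ne0}\omega_\ell|Z_\ell|^2$, so that $|y_p|\le B/K$. If $B\le\sqrt K$, the product is at most $\exp(1+8\operatorname{Re}\sum y_p)$. This has bounded mean, since $|\rho_\ell|\le1/16$ and
\[
\E\exp\Bigl(8\operatorname{Re}\sum_p y_p\Bigr)=\prod_{\ell\ge1}(1-16\rho_\ell^2)^{-1}.
\]
If $B>\sqrt K$, the product is at most $e^{B/4}$. This case contributes at most $e^{-\sqrt K/4}\E e^{B/2}\le\exp(-\sqrt K/4+\sum_{\ell\ne0}\omega_\ell)$, which tends to $0$.

So we may pass to the limit term by term in \eqref{eq:second}. For $j\ge2$, the power sum $\sum y_p^j$ is at most $B^jK^{1-j}$ in modulus, so all its moments tend to $0$. The sum $\sum y_p$ has bounded moments. By Newton's identities, we may replace $\mathrm e_q$ by $(\sum y_p)^q/q!$. It follows that
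\[
\E L^2\to\prod_\nu(1-\gamma_\nu^2)^{-1}.
\]

Now fix a finite set $\Lambda$ of labels $\nu$. Let $\xi$ be the vector of sums $K^{-1/2}\sum_je(\ell x_j)$ at the corresponding frequencies $\ell$. By the central limit theorem and rotation invariance, its entries converge to independent complex Gaussians. Their variances are $1$ under the uniform law and $1+\gamma_\nu$ under the law with pairs. Let $L_\Lambda$ be the likelihood ratio of these two limits. It is the likelihood ratio of the exponential variables $|\xi_\nu|^2$, and $\E L_\Lambda^2=\prod_{\nu\in\Lambda}(1-\gamma_\nu^2)^{-1}$.

Any subsequential limit $(L_\infty,\xi_\infty)$ of $(L,\xi)$ under the uniform law satisfies $\E[L_\infty\mid\xi_\infty]=L_\Lambda$, by uniform integrability. Hence
\[
\E(L_\infty-L_\Lambda)^2\le\prod_\nu(1-\gamma_\nu^2)^{-1}-\prod_{\nu\in\Lambda}(1-\gamma_\nu^2)^{-1}.
\]
Letting $\Lambda$ increase completes the proof.
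\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
Fix finitely many distinct points $x_j\in J$, numbers $\varepsilon_j\in(0,1)$, and weights $\eta_j>0$ with $\sum\eta_j\le1/16$. Constants may depend on these choices and on $\beta$. Put
\[
K=\lfloor n^{2\alpha}\rfloor,\qquad q_j=n\,2^{-\lfloor x_j\log_2n\rfloor},\qquad B_j=\lfloor\varepsilon_jq_j\rfloor,\qquad H=\lfloor n^\beta/10\rfloor .
\]

The deck has $K$ red cards. For each $j$ and each integer $y\in(B_j,2B_j]$, there are $\lfloor\eta_jK/2B_j\rfloor$ red pairs whose two cards are at distance $\lfloor yq_j\rfloor$. The remaining red cards are single. Lay out the pairs and single cards one after another from the top, each preceded by $\lceil n^{4\alpha}\rceil$ black cards. The last red card is then at a position $T=O(n^{6\alpha})$. Put one card of each of $m_n-2$ further types at positions $T+3H,\,T+6H,\dots$, and call these cards \emph{special}. All other cards are black.

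Fix $x\in J$ different from all the $x_j$, and let $a=2^{\lfloor x\log_2n\rfloor}$. Then $n^\alpha\le N\le2n^{3\alpha/2}$.

\smallskip
\emph{The red cards.} Since $T=o(n)$, the points $X_1,\dots,X_T$ are within $o(1)$ in total variation of the first $T$ points of a Poisson process of rate $n$. Indeed, their density ratio is $\mathbb P(\mathrm{Poi}(n(1-X_T))=n-T)/\mathbb P(\mathrm{Poi}(n)=n)$, which tends to $1$ in probability. So we may treat $Y_1,\dots,Y_T$ as a random walk on the circle whose steps have Fourier coefficients
\[
z_\ell=(1-\ii\vartheta)^{-1},\qquad\vartheta=2\pi\ell/N .
\]
A sum of at least $n^{4\alpha}$ steps is uniform up to an error $O(e^{-n^\alpha/C})$. Thus, up to $o(1)$, the red locations form the pair model above, with $b_p(\ell)=z_\ell^{d}$ for a pair at distance $d$.

Fix $j$, drop it from the notation, and let $h=N/q$, which is a power of $2$. The pairs of this family contribute $(\eta+o(1))\operatorname{Re}g(\ell)$ to $\rho_\ell$, where $g(\ell)$ is the average of $z_\ell^{\lfloor yq\rfloor}$ over $B<y\le2B$. For every $d\ge Bq-1$, Bernoulli's inequality gives
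\begin{equation}\label{eq:env}
|z_\ell|^d\le\frac C{1+(\ell/h)^2}.
\end{equation}
In particular $\sum\omega_\ell=O(n^{\alpha/2})=o(\sqrt K)$.

If $x>x_j$, then $h\to0$, and \eqref{eq:env} gives $\sum_{\ell\ge1}|g(\ell)|^2\to0$.

If $x<x_j$, then $h\to\infty$ and $h\le2\sqrt q$. Replacing $\lfloor yq\rfloor$ by $yq$ changes $g(\ell)$ by at most $\vartheta$ times the bound \eqref{eq:env}. The squares of these changes sum to $O(h/q^2)$, so we make this replacement. When $\ell=\nu h$ we have $q\vartheta=2\pi\nu$. Expanding $\log(1-\ii\vartheta)$ to second order gives
\[
g(\nu h)\to G_\nu(\varepsilon):=\int_1^2e^{-2\pi^2\nu^2\varepsilon v}\,dv ,
\]
and by \eqref{eq:env} the convergence holds in $\ell^2$.

The other frequencies are negligible. Those with $\ell>hq^{1/4}$ contribute $O(hq^{-3/4})$ to $\sum|g(\ell)|^2$, by \eqref{eq:env}. For $\ell\le hq^{1/4}$, the argument of $z_\ell^q$ is $2\pi\ell/h+O(q^{-5/4})$. If $h\nmid\ell$, it follows that $|1-z_\ell^q|\ge\|\ell/h\|/C$, where $\|\cdot\|$ is the distance to the nearest integer. Summing the geometric series,
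\[
|g(\ell)|\le\frac{C}{B\,\|\ell/h\|\,(1+(\ell/h)^2)} .
\]
The squares of these bounds sum to $O(h^2/B^2)=o(1)$.

The ratio of the values of $h$ for two different families tends to $0$ or $\infty$. So any bounded sets of their multiples are eventually disjoint. Proposition \ref{prop:pairs} now applies. The distance of the red locations from a uniform sample tends to $\tau(\gamma^x)$, where $\gamma^x$ lists the numbers $\eta_jG_\nu(\varepsilon_j)$ with $\nu\ge1$ and $x_j>x$.

\smallskip
\emph{The black cards.} Let $\bar w$ be the deck with the special cards colored black. Its distance from uniform is at least that of the red locations. For the reverse inequality, we show that replacing the black locations by independent uniform points changes the law of the shuffled deck by $o(1)$.

The shuffled deck is determined by the numbers of black points in the intervals into which the red points cut $[0,1]$. Under the uniform law these intervals all have length at least $n^{-5\alpha}$ with probability $1-o(1)$. The same holds for the red locations, because $\E L^2$ is bounded.

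Condition on $X_1,\dots,X_T$, assuming as we may that $X_T<1/2$. The other $n-T$ locations are then independent, with density $1+O(1/a)$. Making them exactly uniform costs $O(\sqrt n/a)=o(1)$. Their interval counts now form a multinomial vector with $n'=n-T$ trials. If one point is added to a given cell of probability $p$, the resulting law has density $(\text{count in that cell})/((n'+1)p)$ with respect to the multinomial law with $n'+1$ trials. The two laws are therefore at distance at most $(n'p)^{-1/2}$. So the black cards among the first $T$ can be made uniform one at a time, at total cost $O(Tn^{(5\alpha-1)/2})=o(1)$.

Adding independent uniform black points to a uniform red sample produces the law $U$. Hence $\|P_a^{\bar w}-U\|_{TV}\to\tau(\gamma^x)$.

\smallskip
\emph{The special cards.} With probability $1-o(1)$, every pile has between $N/2$ and $2N$ cards. Mark the pile containing card $T$, and for each special card $i$ mark the piles containing cards $i-H$ and $i+H$. Split the piles into blocks, with each marked pile a block of its own and each run of unmarked piles a block. Condition on the labels and the number of cards in each block. Condition also on the final positions of all cards in the piles up to the first marked one. There are $O(n^{6\alpha})$ of these cards, and they include the red ones.

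The remaining blocks then occupy a uniformly random partition of the remaining positions, with the given sizes. Each unmarked block is shuffled independently within its own set of positions. Outside the exceptional event, each special card is the only one in its block and lies in the middle half of it. That block has $n_0\ge H$ cards in $a_0\ge n_0/2N$ piles, so $n_0/a_0^2\le Cn^{-\beta/2}$.

Proposition \ref{prop:one} with $r=\lceil12/\beta\rceil$ shows that the rank of each special card in its block is uniform up to $O(n^{-2})$ in total variation. So, up to $o(1)$, the special cards occupy uniformly random distinct places among the remaining positions. This differs from a uniform choice among all non-red positions by $O(m_nn^{6\alpha-1})=o(1)$. We conclude that
\[
d_w(\lfloor x\log_2n\rfloor)=d_{\bar w}(\lfloor x\log_2n\rfloor)+o(1)\to\tau(\gamma^x).
\]

\smallskip
\emph{Choosing the parameters.} As $\varepsilon\to0$, we have $\sum_\nu G_\nu(\varepsilon)^2\to\infty$. Given numbers $s_j>0$, let each $\varepsilon_j\to0$, and define $\eta_j$ by $\eta_j^2\sum_\nu G_\nu(\varepsilon_j)^2=s_j^2$. Then $\eta_j\to0$, so the entries of $\gamma^x$ tend to $0$ uniformly. The log-likelihood ratio of the exponential variables is a sum of independent terms, and the central limit theorem gives
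\[
\tau(\gamma^x)\to2\Phi\Bigl(\tfrac12\Bigl(\sum_{x_j>x}s_j^2\Bigr)^{1/2}\Bigr)-1 .
\]
Step functions of this form approximate $f$ at its continuity points. A diagonal argument gives decks for which the theorem holds on a countable dense set of these points. Since $d_w$ is nonincreasing, it holds at all of them.
\end{proof}

\end{document}
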